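# Moment-angle manifolds are determined by their homotopy type, but not by their cohomology ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that homotopy equivalent moment-angle manifolds are diffeomorphic. No hypothesis on the underlying spheres and no compatibility with the torus actions is needed. We also answer the cohomological rigidity problem for moment-angle manifolds in the negative: there are simple polytopes whose moment-angle manifolds have isomorphic bigraded integral cohomology rings but are not homotopy equivalent.

## 1. Introduction

Let $K$ be a simplicial $(n-1)$-sphere with vertex set $[m]$. The space
$$Z_K=\{z\in (D^2)^m:\ \{i:|z_i|<1\}\in K\}$$
is a closed 2-connected topological manifold of dimension $m+n$ [BP]. By a *moment-angle manifold* we mean $Z_K$ with a smooth structure for which the coordinate action of $T^m$ is smooth. If $K$ is dual to a simple polytope $P$, the presentation of $Z_P=Z_K$ as an intersection of quadrics gives such a structure. One also exists when $K$ is starshaped, that is, underlies a complete simplicial fan [PU], and in fact for every PL sphere [D, CJ].

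### Previous results

Diffeomorphism types of moment-angle manifolds have been determined one family at a time. Building on McGavran [Mc] and Bosio–Meersseman [BM], Gitler and López de Medrano [GL] showed that even-dimensional dual-neighbourly polytopes give connected sums of products of spheres. Chen, Fan and Wang [CFW] determined the effect of cutting off a vertex. Iriye [I] and Kovyrshina–Panov [KP] identified further connected sums, including those of all odd-dimensional neighbourly starshaped spheres.

For arbitrary odd-dimensional neighbourly spheres, Membrillo Solis and Theriault [MT] obtained a homotopy equivalence with a connected sum, and left open whether there is a homeomorphism. The problem of recognizing connected sums is posed in [KP] in three versions: smooth, topological and homotopical. Gkeneralis [G] studies rigidity under *equivariant* homotopy equivalence.

The basic classification question is the **cohomological rigidity problem** ([BEMPP, Problem 3.3], [FMW, Problem 2]): are moment-angle manifolds with isomorphic graded, or bigraded, cohomology rings diffeomorphic? The answer is yes for some classes, such as Pogorelov polytopes [BEMPP, FMW]. The analogous problem for toric manifolds was recently answered negatively in [FGIL].

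### New results

**Theorem A.** *Homotopy equivalent moment-angle manifolds are diffeomorphic. A moment-angle manifold that is homotopy equivalent to a connected sum of products of spheres, with any numbers of factors, is diffeomorphic to it.*

So the smooth, topological and homotopy classifications of moment-angle manifolds coincide, as do the three versions of the problem in [KP]. All invariant smooth structures on a given $Z_K$ are diffeomorphic. Combined with [MT], the theorem shows that every odd-dimensional neighbourly PL sphere other than the boundary of a simplex gives a smooth connected sum of products of two spheres.

The homotopy type cannot be replaced by the cohomology ring in either half of Theorem A.

**Theorem B.** *There are simple polytopes $P,Q$ of the same dimension $n$, each with $n+20$ facets, such that $H^*(Z_P;\mathbb Z)\cong H^*(Z_Q;\mathbb Z)$ as bigraded rings, but $Z_P$ and $Z_Q$ are not even stably homotopy equivalent.*

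**Theorem C.** *There is a starshaped, minimally non-Golod sphere $K$ such that $Z_K$ has the integral cohomology ring of a connected sum of products of two spheres, but is not homotopy equivalent to any connected sum of products of spheres.*

The proof of Theorem A starts from the decompositions $Z_K=\partial(W\times D^2)$ used in [GL, CFW]. We show that they single out a stable fundamental class $\mu$. Among all stable fundamental classes, $\mu$ is killed by the greatest weighted number of maps to any simply connected $\pi$-finite space. This extremal property is homotopy invariant, and the case of equality produces a homotopy equivalence preserving $\mu$. Surgery then gives a diffeomorphism. The counting is in the spirit of Lovász [Lo]. We do not claim that a given homotopy equivalence is homotopic to a diffeomorphism.

## 2. Fully spun manifolds

Manifolds are smooth and compact, corners are rounded, and framings are stable. We write $\Omega_N(X)=\pi_N^s(X_+)$ for framed bordism.

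Let $M$ be a closed simply connected $N$-manifold. A *book* on $M$ is an identification
$$M=\partial(W\times D^2)=(W\times S^1)\cup(\partial W\times D^2).$$
Let $r:M\to W$ be the projection, let $\iota:W\to M$ be the inclusion of the page $W\times\{1\}$, and put $e=\iota r$. Since $r\iota=\mathrm{id}$, the page is simply connected. Since $\dim W=N-1$, the map $e$ has degree zero.

Call $M$ *fully spun* if it has books whose maps $e_1,\dots,e_t$ satisfy $(e_1\cdots e_t)^*=0$ on $\widetilde H^*(M;\mathbb Z)$.

**Theorem 2.1.** *Homotopy equivalent fully spun manifolds of dimension $N\ge5$ are diffeomorphic.*

The only moment-angle manifold of dimension below 5 is $S^3$. So Theorem A follows from Theorem 2.1 and the next proposition.

**Proposition 2.2.** *Moment-angle manifolds, and connected sums of products of spheres of dimension at least 2, are fully spun.*

*Proof.* The $v$-th coordinate circle acts smoothly on $Z_K$, and freely away from the codimension-two fixed set $\{z_v=0\}$. The free part is a trivial principal bundle, because $\{z_v>0\}$ is a continuous section. Approximate this by a smooth section. The complement of an open invariant tubular neighbourhood of the fixed set becomes $W\times S^1$, and the closed neighbourhood becomes $\partial W\times D^2$. This is a book.

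Its map $e_v$ and the map replacing $z_v$ by $|z_v|$ both factor through $Z_K/S^1$. The induced maps are homotopic on the deformation retract $W\subset Z_K/S^1$. Moving $|z_v|$ linearly to 1, we see that $e_v$ is homotopic to the map replacing $z_v$ by 1. Hence $e_1\cdots e_m$ is null-homotopic.

Now let $M=\#_kM_k$, where each $M_k$ is a product of spheres. Choose one factor in each summand and write
$$M_k=\Pi_k\times S^{d_k}=\partial(\Pi_k\times D^{d_k-1}\times D^2).$$
Then $M$ has a book whose page is the boundary connected sum of the $\Pi_k\times D^{d_k-1}$. On $H^j(M)=\bigoplus_kH^j(M_k)$, for $0<j<N$, its map $e^*$ kills the monomials involving a chosen factor and fixes the others. Every monomial of positive degree is killed for some choice. ∎

Given a book, put $c=1-e_*$. This operator acts on every generalized homology group of $M$. Orient $M$.

**Lemma 2.3.**

(a) *For $x\in H^*(M;\mathbb Z)$ we have $c(x\cap[M])=e^*x\cap[M]$.*

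(b) *If $\nu\in\Omega_N(M)$ is represented by a framing of $M$ together with the identity map, then $c\nu$ is represented by a framing that extends over $W\times D^2$.*

*Proof.* Let $M_+\subset W\times S^1$ be the product of $W$ with a closed arc around 1, and let $M_-$ be the closure of its complement. Then $M_-$ deformation retracts onto $W\times\{-1\}$, whose inclusion is homotopic to $\iota$. So $c$ kills every class coming from $M_-$.

(a) The class $x-e^*x$ vanishes on $M_+$, so its Poincaré dual comes from $M_-$ and is killed by $c$. Also $e_*(e^*x\cap[M])=x\cap e_*[M]=0$.

(b) The inclusion $M_+\subset W\times D^2$ is a homotopy equivalence, so the framing of $M_+$ extends over $W\times D^2$. Restricting the extension to $M$ gives a class $\nu'$ with $r_*\nu'=0$. The two framings agree on $M_+$, so $\nu-\nu'$ vanishes in $\Omega_N(M,M_-)$. Thus $c\nu=c\nu'=\nu'$. ∎

Let $\mathcal F(M)\subset\Omega_N(M)$ be the set of classes with Hurewicz image $[M]$. Each operator $c$ preserves $\mathcal F(M)$.

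**Proposition 2.4.** *Let $M$ be fully spun. After repeating the list of books sufficiently often, $C=c_t\cdots c_1$ has the following properties.*

1. *It vanishes on $H_j(M;G)$ for all $j<N$ and all abelian groups $G$.*
2. *It is constant on $\mathcal F(M)$. Its value $\mu=C\mu$ is represented by a framing of $M$ that extends over $W_t\times D^2$.*

*Proof.* We have $TM\oplus\mathbb R\cong r_i^*TW_i\oplus\mathbb R^2$. So the class of $TM$ in $\widetilde{KO}(M)$ is fixed by every $e_i^*$. By universal coefficients and the Atiyah–Hirzebruch spectral sequence, $(e_1\cdots e_t)^*$ is nilpotent on $\widetilde{KO}(M)$. Hence $M$ admits a framing.

By Lemma 2.3(a), $C(x\cap[M])=(e_1\cdots e_t)^*x\cap[M]$. So $C$ vanishes on $H_j(M;\mathbb Z)$ for $j<N$, and $C^2$ vanishes on $H_j(M;G)$.

The kernel of $\Omega_N(M)\to H_N(M)$ has a finite natural filtration whose quotients are subquotients of the groups $H_j(M;\pi^s_{N-j})$ with $j<N$. A power of $C$ therefore kills this kernel and is constant on $\mathcal F(M)$. Apply it to the class of a framing and use Lemma 2.3(b). ∎

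## 3. The counting argument

This section proves the following statement.

**Proposition 3.1.** *Let $M$ and $M'$ be homotopy equivalent fully spun manifolds. For suitable orientations, with classes $\mu,\mu'$ as in Proposition 2.4, there is a homotopy equivalence $h:M'\to M$ with $h_*\mu'=\mu$.*

### Adding maps that agree on a page

Fix a book on $M$ and a class $\nu\in\Omega_N(M)$. For a map $g:W\to Y$, let $\mathcal E_g$ be the space of maps $f:M\to Y$ with $f\iota=g$.

Collapsing each disc $\{w\}\times D^2$, $w\in\partial W$, is a homotopy equivalence relative to the page. It identifies $\mathcal E_g$, up to homotopy, with the loop space at $g$ of the space of maps $W\to Y$ that agree with $g$ on $\partial W$. Therefore $\Gamma_g=\pi_0\mathcal E_g$ is a group, with product $*$ and unit $gr$. In any homology theory $h_*$,
$$(f*f')_*=f_*+f'_*-(gr)_*.\tag{1}$$

To see this, write $f*f'=(f\cup f')\circ\gamma$, where $\gamma:M\to M\cup_WM$ is the pinch map. Let $i_1,i_2$ be the two inclusions of $M$. Let $p_1,p_2$ be the two retractions, each equal to the identity on one copy and to $e$ on the other. They are jointly injective on
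$$h_*(M\cup_WM)=h_*(W)\oplus\ker r_*\oplus\ker r_*.$$
Since $p_j\gamma\simeq\mathrm{id}$, we get $\gamma_*=i_{1*}+i_{2*}-(i_1e)_*$, which gives (1).

It follows that
$$\lambda_g:\Gamma_g\to\Omega_N(Y),\qquad \lambda_g(f)=f_*(c\nu)=f_*\nu-g_*r_*\nu,\tag{2}$$
is a homomorphism.

**Lemma 3.2.** *Suppose there is a map $\rho:M\to W$ with $\rho\iota=\mathrm{id}$ and $\rho_*\nu=0$. Then some self-homotopy equivalence of $M$ takes $\nu$ to $c\nu$.*

*Proof.* Put $\phi=\mathrm{id}_M*(\iota\rho)\in\Gamma_\iota$. By (1), $\phi_*=1+u$, where $u=\iota_*(\rho_*-r_*)$. Since $u\iota_*=0$, we have $u^2=0$. So $\phi$ is an isomorphism on integral homology, hence a homotopy equivalence. Finally, $\phi_*\nu=\nu-e_*\nu$. ∎

### Counting maps

A space $E$ is *$\pi$-finite* if it has finitely many components, each with finitely many nonzero homotopy groups, all finite. Its homotopy cardinality [BD] is
$$|E|=\sum_{[x]\in\pi_0E}\ \prod_{k\ge1}|\pi_k(E,x)|^{(-1)^k}.$$
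For a fibration $E\to B$ of such spaces, the long exact sequence gives $|E|=\sum_{[b]\in\pi_0B}|B_b|\,|E_b|$. Here $B_b$ is the component of $b$ and $E_b$ is the fibre over $b$.

A *test space* is a simply connected $\pi$-finite space. For a test space $Y$, the space $\mathrm{Map}(M,Y)$ is $\pi$-finite. Define
$$n_Y(\nu)=\bigl|\{f\in\mathrm{Map}(M,Y):f_*\nu=0\}\bigr|.$$
This is the homotopy cardinality of a union of components. It depends only on the homotopy type of the pair $(M,\nu)$.

**Lemma 3.3.** *We have $n_Y(\nu)\le n_Y(c\nu)$. If equality holds, then every $g:W\to Y$ has an extension $f:M\to Y$ with $f_*\nu=0$.*

*Proof.* Use the restriction fibration $\mathrm{Map}(M,Y)\to\mathrm{Map}(W,Y)$. Its fibre $\mathcal E_g$ is equivalent to a loop space, so all its components have the same homotopy cardinality. By (2), there are weights $w_g>0$ such that
$$n_Y(\nu)=\sum_{[g]}w_g\cdot\#\lambda_g^{-1}(-g_*r_*\nu),\qquad n_Y(c\nu)=\sum_{[g]}w_g\cdot\#\ker\lambda_g.$$
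A fibre of a homomorphism is either empty or a coset of the kernel. Both assertions follow. ∎

The page is not a test space, so we need to approximate it by test spaces.

**Lemma 3.4.** *If $n_Y(\nu)=n_Y(c\nu)$ for every test space $Y$, then the map $\rho$ of Lemma 3.2 exists.*

*Proof.* **Step 1: a tower.** The group $\Omega_N(W)$ is finite, because $H_N(W;\mathbb Q)=0$. Let $\ell\geq 2$ annihilate it, let $\mathbb S/\ell$ be the Moore spectrum, and put
$$Y_0=\Omega^\infty\tau_{\le N}(\Sigma^\infty W\wedge\mathbb S/\ell).$$
This is a test space. The natural map $g_0:W\to Y_0$ is injective on $\Omega_N$, because the composite $\Sigma^\infty W\to\Sigma^\infty Y_0\to\tau_{\le N}(\Sigma^\infty W\wedge\mathbb S/\ell)$ is injective on $\pi_N$.

The profinite completion of the simply connected finite complex $W$ has homotopy groups $\widehat{\pi_kW}$ ([AM, §6], [S, §3]). Taking a cofinal sequence in the system defining it, we obtain a tower of fibrations of test spaces $\cdots\to Y_1\to Y_0$ and compatible maps $g_s:W\to Y_s$ inducing $\widehat{\pi_kW}\cong\varprojlim\pi_kY_s$.

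**Step 2: the map $\Gamma_{\mathrm{id}_W}\to\varprojlim\Gamma_{g_s}$ is profinite completion.** Filter $\partial W=W^0\subset W^1\subset\cdots\subset W$ by adding one cell at a time. For $g:W\to Y$ with $Y$ simply connected, let $G_k^j(Y)$ be $\pi_k$, based at $g$, of the space of maps $W^j\to Y$ agreeing with $g$ on $\partial W$. Adding a $d$-cell gives natural exact sequences
$$G^{j-1}_{k+1}(Y)\to\pi_{d+k}Y\to G^j_k(Y)\to G^{j-1}_k(Y)\to\pi_{d+k-1}Y\qquad(k\ge1).$$
All arrows are homomorphisms. For $k=1$ the last one is the obstruction to extending a self-homotopy over the cell, which is additive because $Y$ is simply connected.

By induction, the groups $G_k^j(W)$ are polycyclic and the groups $G_k^j(Y_s)$ are finite. Profinite completion is exact on polycyclic groups, and inverse limits are exact on towers of finite groups. The five lemma and induction on $j$ give $\widehat{G_k^j(W)}\cong\varprojlim G_k^j(Y_s)$. The case $k=1$, $W^j=W$ is the claim.

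**Step 3.** By Lemma 3.3, the finite sets $\{f\in\Gamma_{g_s}:f_*\nu=0\}$ are nonempty. They form an inverse system, so they contain a compatible sequence $(f_s)$. By Step 2, the image of $\Gamma_{\mathrm{id}_W}$ is dense in $\varprojlim\Gamma_{g_s}$, so some $\rho\in\Gamma_{\mathrm{id}_W}$ maps to $f_0$. Then $g_{0*}\rho_*\nu=0$, and so $\rho_*\nu=0$. ∎

*Proof of Proposition 3.1.* Choose a homotopy equivalence $h_0:M'\to M$, and orientations for which it has degree one. By Lemma 3.3 and Proposition 2.4,
$$n_Y(\nu)\le n_Y(C\nu)=n_Y(\mu)$$
for all $\nu\in\mathcal F(M)$ and all test spaces $Y$. In the same way, $\mu'$ maximizes every $n_Y$ on $\mathcal F(M')$. By homotopy invariance, $\nu_0=h_{0*}\mu'$ maximizes every $n_Y$ on $\mathcal F(M)$.

Put $\nu_i=c_i\nu_{i-1}$, so that $\nu_t=\mu$. All the inequalities
$$n_Y(\nu_0)\le n_Y(\nu_1)\le\cdots\le n_Y(\nu_t)$$
must be equalities. Lemmas 3.4 and 3.2 give self-equivalences $\phi_i$ of $M$ with $\phi_{i*}\nu_{i-1}=\nu_i$. Take $h=\phi_t\cdots\phi_1h_0$. ∎

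## 4. Surgery: proof of Theorem 2.1

Take $h$ as in Proposition 3.1. Represent $\mu$ and $\mu'$ by framings that extend over $A=W_t\times D^2$ and over the corresponding filling $A'$ of $M'$. Since $h_*\mu'=\mu$, there is a connected framed bordism $V$ from $M$ to $M'$, with a map $F:V\to M\times[0,1]$ that restricts to $\mathrm{id}$ and $h$ on the two ends.

This is a degree-one normal map, with the trivial bundle over the target. If its surgery obstruction $\theta\in L_{N+1}(\mathbb Z)$ vanishes, then $V$ can be replaced by an $h$-cobordism, and $M\cong M'$ [Bd]. For $N$ even the obstruction group is zero. So let $N+1=2k$.

Form the closed framed manifold $X=A\cup V\cup A'$. Replacing $V$ by $V\#(-X)$, we may assume that $X$ is framed null-bordant. The inclusions $M\to A$ and $M'\to A'$ have homotopy sections. So they are surjective on homology and injective on cohomology.

**The case $k$ even.** The intersection forms of $A$, $A'$ and $M\times[0,1]$ vanish. By Novikov additivity, $8\theta=\operatorname{sign}V=\operatorname{sign}X=0$.

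**The case $k$ odd.** Use $\mathbb F_2$ coefficients, and put $K_k=K(\mathbb Z/2,k)$. We use the following description of the Kervaire invariant ([Bn], [Bd, III.4]).

- One has $\pi^s_{2k}(K_k)=\mathbb Z/2$.
- Pushing the framed fundamental class forward along $x\in H^k(X)$ defines a quadratic refinement $q(x)$ of the cup product pairing. Its Arf invariant is a framed bordism invariant, so here it is zero.
- The same formula defines $q$ on $H^k(V,\partial V)$, and $\theta$ is the Arf invariant of its restriction to the surgery kernel.

Extend $F$ by the identity to a degree-one map from $X$ to the Poincaré complex
$$X_0=A\cup(M\times[0,1])\cup_hA'.$$
Then $H^k(X)$ is the orthogonal sum of the surgery kernel and $H^k(X_0)$. It therefore suffices to find a Lagrangian in $H^k(X_0)$ on which $q$ vanishes.

Let $\Lambda$ be the image of the Mayer–Vietoris coboundary $\delta:H^{k-1}(M)\to H^k(X_0)$. Duality in $M$ gives $\Lambda^\perp=\ker(H^k(X_0)\to H^k(M))$. By the injectivity noted above, this is the kernel of $H^k(X_0)\to H^k(A)\oplus H^k(A')$, which is $\Lambda$. So $\Lambda$ is a Lagrangian.

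For $y\in H^{k-1}(M)$, let $\sigma y:\Sigma(M_+)\to K_k$ represent its suspension. For $\nu\in\Omega_N(M)$, put
$$\kappa(\nu,y)=(\sigma y)_*(\Sigma\nu)\in\mathbb Z/2.$$
This is additive in $\nu$. It is additive in $y$, because maps out of $\Sigma(M_+)$ can be added using the suspension coordinate. It also satisfies $\kappa(e_{i*}\nu,y)=\kappa(\nu,e_i^*y)$.

On $X$, the class $\delta y$ is the composite of $\sigma y$ with the collapse $X\to\Sigma(M_+)$ onto a bicollar of $M$. This collapse takes the framed fundamental class to $\pm\Sigma\mu$. Hence
$$q(\delta y)=\kappa(\mu,y)=\kappa(C\mu,y)=\kappa(\mu,C^*y)=0,$$
where the transpose $C^*$ vanishes on $H^{k-1}(M)$ by Proposition 2.4(1). So $\theta=0$. This proves Theorem 2.1 and Theorem A. ∎

## 5. Cohomology rings with few products

Write $K_S$ for the full subcomplex of $K$ on $S\subset[m]$. We use the standard decompositions ([BP, Theorem 4.5.8], [BBCG])
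$$H^j(Z_K)=\bigoplus_S\widetilde H^{j-|S|-1}(K_S),\qquad \Sigma Z_K\simeq\bigvee_{S\ne\emptyset}\Sigma^{|S|+2}K_S.$$
The first holds over any coefficient ring. The product of the summands indexed by $S$ and $T$ is zero unless $S\cap T=\emptyset$, in which case it is induced by $K_{S\cup T}\subset K_S*K_T$. The bidegree of $\widetilde H^a(K_S)$ is equivalent to the pair $(a,|S|)$.

We also use two forms of Spanier–Whitehead duality. If $K$ is a sphere, then $K_S$ and $K_{[m]\setminus S}$ are dual in it. A complex $L$ on a set $S$ with $S\notin L$ is dual, in $\partial\Delta^S$, to its *Alexander dual* $\{\gamma\subset S:S\setminus\gamma\notin L\}$.

Let $\operatorname{sq}(X)$ be the rank of $Sq^2$ on $H^*(X;\mathbb F_2)$. It is a stable homotopy invariant. It is preserved by duality, since the antipode of the Steenrod algebra fixes $Sq^2$. So for any vertex $v$ of a sphere $K$,
$$\operatorname{sq}(Z_K)=2\sum_{S\not\ni v}\operatorname{sq}(K_S).\tag{3}$$

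Call $(K,v)$ *thin* if all products of positive-degree classes vanish in $H^*(Z_{K\setminus v};\mathbb Z/\ell)$ for every $\ell\ge2$. For $j\ge1$, put
$$G_{a,j}(K,v)=\bigoplus_{v\notin S,\ |S|=j}\widetilde H^a(K_S;\mathbb Z).$$

**Lemma 5.1.** *If $(K,v)$ is thin, then the bigraded ring $H^*(Z_K;\mathbb Z)$ is determined by $m$, $n$ and the groups $G_{a,j}(K,v)$. If these groups are free and not all zero, it is the cohomology ring of a connected sum of products of two spheres.*

*Proof.* Suppose $xy\neq0$, where $x,y$ are indexed by disjoint nonempty sets $S,T$ with $S\cup T\ne[m]$. Then $xy$ is nonzero modulo some $\ell$. Poincaré duality over $\mathbb Z/\ell$ gives a class $z$, indexed by $[m]\setminus(S\cup T)$, with $xyz\ne0$. Two of the three index sets avoid $v$, which contradicts thinness.

So the only nonzero products of positive-degree classes are pairings of complementary summands into $H^{m+n}=\mathbb Z$. These kill torsion and are perfect modulo torsion. For each nonempty $S\not\ni v$, choose a homogeneous basis of a free complement to the torsion in $\widetilde H^*(K_S)$, and a dual basis in $\widetilde H^*(K_{[m]\setminus S})$. This gives the whole multiplication table. The remaining torsion is determined by
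$$\operatorname{Tors}\widetilde H^a(K_{[m]\setminus S})\cong\operatorname{Tors}\widetilde H^{n-1-a}(K_S).\qquad∎$$

## 6. Proof of Theorem B

We construct four polytopes related by two commuting bistellar moves. The moves interact on only one complementary pair of full subcomplexes. We obtain them by crossing walls in a Gale diagram, as in [BM].

### Step 1. Four small complexes

Let $E^{10}$ be the PL triangulation of $\mathbb{CP}^2$ on the vertex set $[9]$ [KB]. Let $\alpha_1$ be one of its 4-simplices, and let $\alpha_2=[9]\setminus\alpha_1$.

The complement of the closed simplex $\alpha_1$ is homotopy equivalent to $S^2$. It deformation retracts onto the full subcomplex on the four vertices of $\alpha_2$, so that subcomplex is $\partial\alpha_2$. Put
$$E^{00}=E^{10}\setminus\{\alpha_1\},\qquad E^{01}=E^{00}\cup\{\alpha_2\},\qquad E^{11}=E^{10}\cup\{\alpha_2\}.$$
The inclusion $\partial\alpha_2\subset E^{00}$ is a homotopy equivalence. Hence
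$$E^{00}\simeq S^2,\qquad E^{11}\simeq S^4,\qquad E^{10}=\mathbb{CP}^2,\qquad E^{01}\simeq *.\tag{4}$$

### Step 2. Polytopes from coloured points

Take $m$ points $p_i\in\mathbb R^8$ in general position. Divide them into a red set $I$ and a blue set $J$ whose convex hulls meet. Put
$$P=\Bigl\{(x,y)\in\Delta^I\times\Delta^J:\ \sum_{i\in I}x_ip_i=\sum_{j\in J}y_jp_j\Bigr\}.$$
Every affine dependence involves at least ten points, so $P$ is a simple polytope of dimension $n=m-10$. Its dual sphere is
$$K=\{\sigma:\operatorname{conv}(I\setminus\sigma)\cap\operatorname{conv}(J\setminus\sigma)\ne\emptyset\}.\tag{5}$$
The facets of $K$ are the complements of the ten-point sets whose Radon partition is their partition by colour.

### Step 3. The configuration

Identify $[9]$ with the vertices of a simplex $A\subset\mathbb R^8$, and colour them red. Let $h_i$ be the sum of the barycentric coordinates outside $\alpha_i$, and let $H_i=\{h_i=0\}$. Add the following points.

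- For each $\gamma\subset[9]$ not in $E^{11}$, add nine blue points spanning a small simplex with the barycentre of $\gamma$ in its interior.
- For $i=1,2$, add a set $\beta_i\subset H_i$ of $9-|\alpha_i|$ blue points. They span a small simplex that meets $\alpha_i$ transversally within $H_i$, at the common barycentre of the two simplices.
- Add $2s$ points, coloured alternately, along an affine copy of the moment curve. Place them in the interiors of both $A$ and the blue simplex around the barycentre of $A$.

The convex hull of the barycentres of the non-faces of $E^{00}$ misses $E^{00}$. So if the blue simplices are small enough, $\operatorname{conv}J$ misses $E^{00}$. The nine-point sets $R_i=\alpha_i\cup\beta_i$ are disjoint, and $h_i>0$ at every point outside $R_i$.

Perturb all points slightly, keeping $R_i\subset H_i$. This preserves the stated intersection and positivity properties. We can arrange that $R_1$ and $R_2$ are the only affinely dependent nine-point sets, since the determinant of any other nine-point set is a nonzero polynomial in the parameters.

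For $\epsilon=\epsilon_1\epsilon_2\in\{0,1\}^2$, translate $\beta_i$ by a much smaller amount, into $\{h_i>0\}$ if $\epsilon_i=1$ and into $\{h_i<0\}$ if $\epsilon_i=0$. The four resulting configurations are in general position. Let $K^\epsilon$ be their spheres, and fix a blue point $v\notin R_1\cup R_2$.

**Claim 1.** *For large $s$, each $(K^\epsilon,v)$ is thin, and all nonempty full subcomplexes of $K^\epsilon$ are connected.*

Put $k=s-5$. Deleting any $k$ points leaves ten alternately coloured points of the moment curve. Their Radon partition is the colour partition. So every $k$-element set is a face of $K^\epsilon$.

By Alexander duality, the reduced cohomology of a nonempty proper full subcomplex, with any coefficients, lies in degrees from $k-1$ to $n-1-k$. A product of two such classes has degree at least $2k-1$. Since $n=2s+\text{const}$, we have $2k-1>n-1-k$ for large $s$. Fix such an $s$ with $k\ge2$.

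**Claim 2.** *If $v\notin S$ and $S\neq I$, then the homotopy type of $K_S^\epsilon$ is independent of $\epsilon_1$ or independent of $\epsilon_2$.*

Changing $\epsilon_i$ can change the Radon partition only of the sets $R_i\cup\{w\}$. Such a set has an affine dependence
$$\sum_{a\in\alpha_i}\lambda_ap_a-\sum_{b\in\beta_i}\lambda_bp_b+\lambda p_w=0,\qquad \lambda_a,\lambda_b>0.\tag{6}$$
Applying $h_i$ shows that $\lambda>0$ when $\epsilon_i=1$, and $\lambda<0$ when $\epsilon_i=0$. So the partition is the colour partition precisely for red $w$ in the first case, and for blue $w$ in the second.

Put $\tau=I\setminus R_i$ and $\sigma=J\setminus R_i$. Changing $\epsilon_i$ from 1 to 0 is then the bistellar move replacing $\partial\tau*\sigma$ by $\tau*\partial\sigma$.

This move preserves the homotopy type of the full subcomplex on $S$ unless $U=S\setminus R_i$ equals $\sigma$ or $\tau$. Indeed:

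- If $U$ contains neither $\sigma$ nor $\tau$, nothing changes.
- If $U$ contains both, a ball is retriangulated.
- If $U=\tau\cup\sigma'$ with $\emptyset\ne\sigma'\subsetneq\sigma$, the simplex $\tau*\sigma'$ is attached along the contractible complex $\partial\tau*\sigma'$. The case with $\sigma$ and $\tau$ exchanged is symmetric.

Since $v\notin S$, we have $U\ne\sigma$. So dependence on both $\epsilon_1$ and $\epsilon_2$ forces $S\setminus R_i=I\setminus R_i$ for $i=1,2$. As $R_1\cap R_2=\emptyset$, this means $S=I$.

**Claim 3.** *The Alexander dual of $K_I^\epsilon$ is $E^\epsilon$.*

By (5), the dual consists of the sets $\gamma\subset I$ whose convex hulls miss $\operatorname{conv}J$. The added red points lie in $\operatorname{conv}J$, so $\gamma\subset[9]$. Every face of $E^{00}$ misses $\operatorname{conv}J$, and every non-face of $E^{11}$ meets it. If $\epsilon_i=1$, then $h_i>0$ on $J$, so $\alpha_i$ misses $\operatorname{conv}J$. If $\epsilon_i=0$, then (6) with $w$ blue shows that $\alpha_i$ meets it.

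Claims 2 and 3, together with (4), give for every $S\not\ni v$ and every $a$
$$\widetilde H^a(K^{00}_S)\oplus\widetilde H^a(K^{11}_S)\cong\widetilde H^a(K^{10}_S)\oplus\widetilde H^a(K^{01}_S),\tag{7}$$
$$\operatorname{sq}K^{10}_S+\operatorname{sq}K^{01}_S-\operatorname{sq}K^{00}_S-\operatorname{sq}K^{11}_S=\begin{cases}1,&S=I,\\0,&S\ne I.\end{cases}\tag{8}$$

### Step 4. Connected sums

Let $K,K'$ be two of the four spheres. Form $L=K\#K'$ along facets containing $v$, identifying the two copies of $v$. A connected sum of polytopal spheres is polytopal. The sphere $L$ has $n$ shared vertices and ten further vertices on each side.

For $S\not\ni v$, the complex $L_S$ is a union $K_T\cup K'_{T'}$ along a possibly empty simplex, where $T,T'$ are the traces of $S$ on the two sides. In degrees $a\ge1$, and with any coefficients, restriction therefore gives
$$\widetilde H^a(L_S)\cong\widetilde H^a(K_T)\oplus\widetilde H^a(K'_{T'}).$$
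A product of classes on disjoint nonempty full subcomplexes of $L\setminus v$ has degree at least 1. It restricts to zero on both sides by Claim 1. So $(L,v)$ is thin.

Counting the sets $S$ with a given trace gives
$$G_{a,j}(L,v)\cong\bigoplus_{i=0}^{10}\bigl(G_{a,j-i}(K,v)\oplus G_{a,j-i}(K',v)\bigr)^{\oplus\binom{10}{i}}\qquad(a\ge1),$$
where terms with $j-i\le0$ are zero. By Claim 1, $G_{0,j}(L,v)$ is free of rank $\binom{20}j-2\binom{10}j$. The same count and (3) give
$$\operatorname{sq}(Z_L)=2^{11}\sum_{T\not\ni v}(\operatorname{sq}K_T+\operatorname{sq}K'_T).$$

Let $P$ and $Q$ be the simple polytopes dual to $K^{00}\#K^{11}$ and $K^{10}\#K^{01}$. By (7) and Lemma 5.1, $H^*(Z_P;\mathbb Z)\cong H^*(Z_Q;\mathbb Z)$ as bigraded rings. By (8),
$$\operatorname{sq}(Z_Q)-\operatorname{sq}(Z_P)=2^{11}\neq0.\qquad∎$$

## 7. Proof of Theorem C

Recall that a complex is *Golod* if all products and Massey products vanish in the positive-degree Koszul homology of its face ring. It is *minimally non-Golod* if it is not Golod but becomes so on deleting any vertex.

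We use a ball of the kind studied by Murai [Mu]. The nine-vertex triangulation $E=E^{10}$ of $\mathbb{CP}^2$ was used for a related purpose, for complexes that are not spheres, by Limonchenko [Li].

### The sphere

For $b\in\mathbb Z_{\ge0}^9$, write $|b|=\sum b_i$. Let $\mathcal U$ be the set of $b$ satisfying at least one of the following:

(i) $|b|\ge28$;

(ii) all $b_i\ge2$, and $\{i:b_i=2\}\in E$.

This set is upward closed, and all its elements have $|b|\ge22$.

For $S\subset[9]\times\{0,\dots,27\}$, let $b_i(S)$ be the least $j\ge0$ with $(i,j)\notin S$. Define the complex
$$\Delta=\{S:b(S)\notin\mathcal U\}.$$

Consider the fan of $(\mathbb{CP}^{27})^9$ in $(\mathbb R^{28}/\mathbb R\mathbf 1)^9$, with rays labelled $(i,j)$. Its maximal cones are
$$C_b=\{p:p_{i,b_i}=\min\nolimits_jp_{i,j}\text{ for all }i\},\qquad b\in\{0,\dots,27\}^9.$$
The cone $C_b$ is spanned by all rays except the $(i,b_i)$. So $\Delta$ underlies the subfan generated by the $C_b$ with $b\notin\mathcal U$.

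Let $\xi_{i,j}=j$. If $p\in C_b$ and $p+s\xi\in C_{b'}$ with $s>0$, then $b'\le b$. Moreover $0\notin\mathcal U$ and $(27,\dots,27)\in\mathcal U$. So every line parallel to $\xi$ meets the support of the subfan in a closed ray, and only the initial point of that ray is on the boundary.

Joining the boundary cones to a new ray $v=-\xi$ therefore gives a complete simplicial fan. Let $K$ be its sphere. Then $K\setminus v=\Delta$.

### Its full subcomplexes

Let $S\not\ni v$ be nonempty, and put $b=b(S)$. If $S$ contains some $(i,j)$ with $j>b_i$, then $\Delta_S$ is a cone with that apex. If $b\notin\mathcal U$, then $\Delta_S$ is a simplex. So assume $S=\{(i,j):j<b_i\}$ and $b\in\mathcal U$. Then $|S|=|b|$.

A face of the Alexander dual of $\Delta_S$ that contains $(i,j)$ remains a face when $(i,b_i-1)$ is added. Hence the dual deformation retracts onto its full subcomplex on the vertices $(i,b_i-1)$. This subcomplex is
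$$L_b=\{\gamma\subset\operatorname{supp}b:\ b-\mathbf 1_\gamma\in\mathcal U\}.$$
There are two cases.

- If all $b_i\in\{2,3\}$, then $L_b$ is the link of $\{i:b_i=2\}$ in $E$. This is $E$ itself for $b=(3,\dots,3)$, and otherwise a sphere, possibly of dimension $-1$.
- Otherwise, condition (i) contributes a skeleton of the simplex on $\operatorname{supp}b$, or nothing. Condition (ii) contributes a cone with apex any $i$ having $b_i\ge4$, or nothing. The union of a $d$-skeleton and a cone has no reduced homology below degree $d$, and collapsing the cone leaves a complex of dimension at most $d$. So $L_b$ has free homology.

Thus all the groups $G_{a,j}(K,v)$ are free, and $\operatorname{sq}(Z_K)\ne0$ by (3).

### Products

Call a nonempty proper subset $S\subset[m]$ *active* if $K_S$ is not acyclic. If $|b|\ge37$, then $L_b$ is a simplex. So active sets avoiding $v$ have between 22 and 36 elements. By Alexander duality, active sets containing $v$ have between $m-36$ and $m-22$ elements.

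A disjoint union of two or more active sets has at least 44 elements if it avoids $v$, and at least $m-14$ if it contains $v$. So it is never active.

Consequently, after deleting any vertex of $K$, every product and every obstruction to constructing a trivial Massey operation lies in a multidegree where Koszul homology vanishes. Thus $(K,v)$ is thin and every vertex deletion is Golod. The sphere $K$ itself is not Golod, by Poincaré duality.

By Lemma 5.1, $Z_K$ has the cohomology ring of a connected sum of products of two spheres. But $Sq^2$ is nonzero on $Z_K$, while it vanishes on every connected sum of products of spheres. ∎

## References

[AM] M. Artin, B. Mazur, *Etale Homotopy*, Lecture Notes in Math. 100, Springer, 1969.

[BBCG] A. Bahri, M. Bendersky, F. Cohen, S. Gitler, The polyhedral product functor: a method of decomposition for moment-angle complexes, arrangements and related spaces, *Adv. Math.* 225 (2010).

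[BD] J. Baez, J. Dolan, From finite sets to Feynman diagrams, in *Mathematics Unlimited*, Springer, 2001.

[Bd] W. Browder, *Surgery on Simply-Connected Manifolds*, Springer, 1972.

[BEMPP] V. Buchstaber, N. Erokhovets, M. Masuda, T. Panov, S. Park, Cohomological rigidity of manifolds defined by right-angled 3-dimensional polytopes, arXiv:1610.07575.

[BM] F. Bosio, L. Meersseman, Real quadrics in $\mathbb C^n$, complex manifolds and convex polytopes, *Acta Math.* 197 (2006).

[Bn] E. H. Brown, Generalizations of the Kervaire invariant, *Ann. of Math.* 95 (1972).

[BP] V. Buchstaber, T. Panov, *Toric Topology*, Amer. Math. Soc., 2015.

[CFW] L. Chen, F. Fan, X. Wang, The topology of the moment-angle manifolds: on a conjecture of S. Gitler and S. López, arXiv:1406.6756.

[CJ] S. Choi, H. Jang, Smooth structures on polyhedral products of disks and spheres, arXiv:2611.24814.

[D] M. Davis, When are two Coxeter orbifolds diffeomorphic?, *Michigan Math. J.* 63 (2014).

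[FGIL] X. Fu, T. Gong, S. O. Ivanov, Y. Li, Cohomological non-rigidity of toric manifolds, arXiv:2609.39707.

[FMW] F. Fan, J. Ma, X. Wang, Cohomological rigidity of manifolds with torus actions: I, arXiv:2004.03362.

[G] I. Gkeneralis, Equivariant rigidity of complex and quaternionic moment-angle manifolds, arXiv:2604.18455.

[GL] S. Gitler, S. López de Medrano, Intersections of quadrics, moment-angle manifolds and connected sums, *Geom. Topol.* 17 (2013).

[I] K. Iriye, On the moment-angle manifold constructed by Fan, Chen, Ma and Wang, arXiv:1608.02673.

[KB] W. Kühnel, T. Banchoff, The 9-vertex complex projective plane, *Math. Intelligencer* 5 (1983).

[KP] V. Kovyrshina, T. Panov, New families of moment-angle manifolds diffeomorphic to connected sums of products of spheres, arXiv:2609.19945.

[Li] I. Limonchenko, Families of minimally non-Golod complexes and their polyhedral products, *Far East. Math. J.* 15 (2015).

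[Lo] L. Lovász, Operations with structures, *Acta Math. Acad. Sci. Hungar.* 18 (1967).

[Mc] D. McGavran, Adjacent connected sums and torus actions, *Trans. Amer. Math. Soc.* 251 (1979).

[MT] A. Membrillo Solis, S. Theriault, Moment-angle manifolds associated to neighbourly triangulations of spheres, arXiv:2605.01396.

[Mu] S. Murai, Spheres arising from multicomplexes, *J. Combin. Theory Ser. A* 118 (2011).

[PU] T. Panov, Y. Ustinovsky, Complex-analytic structures on moment-angle manifolds, *Mosc. Math. J.* 12 (2012).

[S] D. Sullivan, Genetics of homotopy theory and the Adams conjecture, *Ann. of Math.* 100 (1974).
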